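\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\om}{\omega}
\newcommand{\Fam}{\mathcal S}

\title[Exactly $n$ minimal computable numberings]{A family of computably enumerable sets with exactly $n$ minimal computable numberings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ershov asked how many minimal computable numberings, up to equivalence, a family of computably enumerable sets can have. The values $0$, $1$ and $\aleph_0$ were known to occur, and Goncharov realized every finite value for the narrower class of Friedberg numberings. We settle the problem by constructing, for each $n\ge2$, a family with exactly $n$ minimal computable numberings. In particular, two inequivalent minimal numberings need not give rise to a third. The proof is a priority construction on a tree. It uses virtual targets and a dynamic trap to show that a computable numbering of the family either lies above one of $n$ prescribed numberings or is not minimal.
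\end{abstract}

\maketitle

\section{Introduction}

A computable numbering of a family of computably enumerable (c.e.) sets is a uniformly c.e.\ list of its members. One numbering is reducible to another if indices of the first can be translated effectively into indices of the second. The resulting degrees form the \emph{Rogers semilattice} of the family; see \cite{Ershov1977,Ershov1999} for background. Numberings of minimal degree are called \emph{minimal}. They include the injective, or \emph{Friedberg}, numberings, and more generally the \emph{positive} numberings, in which the relation of naming the same set is c.e.

A classical problem of Ershov asks for the possible numbers of minimal elements of a Rogers semilattice; see the survey of Badaev and Goncharov \cite{BG2000}. Three values have long been known. A finite family has a least numbering. The family of all c.e.\ sets has infinitely many inequivalent minimal numberings (see \cite{Ershov1977,BG2000}). V'yugin \cite{Vyugin1973} constructed a computable family with none. The question that remained is whether the number can be finite and greater than one.

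Earlier results point in both directions. Goncharov \cite{Goncharov1980} constructed, for each $n\ge1$, a family with exactly $n$ Friedberg numberings up to equivalence. He also proved that a family with a Friedberg numbering which is not least has infinitely many inequivalent positive numberings \cite{Goncharov1983}. So for $n\ge2$ his families have infinitely many minimal numberings. If the numberings may use an oracle that computes a noncomputable c.e.\ set, while reductions remain computable, then every infinite family with such a numbering has infinitely many minimal ones \cite{Faiz2023}. The closest result to ours is due to Faizrahmanov \cite{Faiz2024}, who constructed a family whose unique minimal numbering is not least. To our knowledge, no finite value greater than one had been either realized or excluded.

We show that all of these values occur.

\begin{theorem}[Main Theorem]\label{thm:main}
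For every $n\ge2$ there is a family $\Fam$ of c.e.\ sets with pairwise inequivalent minimal computable numberings $\alpha_1,\dots,\alpha_n$ such that every minimal computable numbering of $\Fam$ is equivalent to some $\alpha_j$. That is, the Rogers semilattice of $\Fam$ has exactly $n$ minimal elements.
\end{theorem}

Together with the classical examples, this gives the full answer to Ershov's problem: the possible numbers of minimal elements are $0,1,2,\dots$ and $\aleph_0$.

The proof adapts the method by which Cintioli \cite{Cintioli2026} obtained a c.e.\ many-one degree with no least finite-one degree. There, each candidate for the least degree is opposed by a \emph{virtual target}, a pull-back along a computable map built during the construction. Each proposed reduction to the target is then attacked with baits tied to an anchor. Here the target is a pull-back of the candidate numbering itself, and a bait converges to the same set as an anchor unless the reduction identifies the two. The new difficulty is that exactly $n$ candidates must survive. We therefore make a bait only out of indices of $\alpha_1,\dots,\alpha_n$ that the candidate has failed to follow. Two older devices are also used. Different numberings send one index to different sets, as in \cite{Goncharov1980}. Sets are made equal in the limit while differing at every stage, as is customary in constructions of families without minimal numberings; compare \cite{Vyugin1973,Badaev1992}.

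Section~\ref{sec:prelim} contains the notation and a criterion for minimality. Section~\ref{sec:targets} describes the pieces from which the family is assembled. Section~\ref{sec:construction} gives the construction, and Section~\ref{sec:verification} proves Theorem~\ref{thm:main}. The proof does not depend on any of the results quoted above.

\section{Preliminaries and Notation}\label{sec:prelim}

We follow \cite{Soare1987} for computability theory and tree arguments. We write $\varphi_k$ and $W_e$ for the standard lists of partial computable functions and c.e.\ sets, and $\varphi_{k,s}$ and $W_{e,s}$ for their finite approximations. The pairing function satisfies $\langle p,k\rangle\ge p$. An integer $n\ge2$ is fixed throughout, and the numbers $1,\dots,n$ are called \emph{types}.

\subsection{Numberings and Minimality}

A \emph{numbering} of a family $\Fam$ of subsets of $\om$ is a surjection $\nu\colon\om\to\Fam$. It is \emph{computable} if $\{\langle x,y\rangle:y\in\nu(x)\}$ is c.e. We write $\mu\le\nu$ if $\mu=\nu\circ h$ for a total computable $h$, and $\mu\equiv\nu$ if $\mu\le\nu\le\mu$.

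\begin{definition}
A computable numbering $\nu$ of $\Fam$ is \emph{minimal} if every numbering $\mu\le\nu$ of $\Fam$ is equivalent to $\nu$. A \emph{retraction} of $\nu$ to $U\subseteq\om$ is a total computable $h\colon\om\to U$ with $\nu\circ h=\nu$.
\end{definition}

The following criterion is standard.

\begin{lemma}\label{lem:criterion}
A computable numbering $\nu$ of $\Fam$ is minimal if and only if it has a retraction to every c.e.\ set $U$ with $\nu(U)=\Fam$.
\end{lemma}

\begin{proof}
The numberings of $\Fam$ below $\nu$ are the maps $\nu\circ\Lambda$, where $\Lambda$ is total computable and its range $U$ satisfies $\nu(U)=\Fam$. If $g$ reduces $\nu$ to $\nu\circ\Lambda$, then $\Lambda\circ g$ is a retraction to $U$. If $h$ is a retraction to $U$, then $x\mapsto\min\Lambda^{-1}(h(x))$ reduces $\nu$ to $\nu\circ\Lambda$.
\end{proof}

\subsection{Candidates}

We shall enumerate nonempty sets $\alpha_j(x)$, for all types $j$ and all $x\in\om$, and put $\Fam=\{\alpha_1(x):x\in\om\}$. Let $\alpha_j(x)[s]$ be the finite part enumerated before stage $s$. The \emph{candidates} $\gamma_p$ are given by $\gamma_p(z)=\bigcup_s\gamma_p(z)[s]$, where the approximations are as follows. For $p=2e$, put
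\[
\gamma_p(z)[s]=\{y:\langle z,y\rangle\in W_{e,s}\}.
\]
The odd numbers $p$ effectively list the pairs $(j,e)$ with $j$ a type, and for these we put
\[
\gamma_p(z)[s]=
\begin{cases}
\alpha_j(z)[s]&\text{if }z\in W_{e,s},\\
\varnothing&\text{otherwise.}
\end{cases}
\]
The latter sets depend only on earlier stages, so they can be computed at stage $s$.

A candidate is \emph{valid} if its nonempty values are exactly the members of $\Fam$. Every computable numbering of $\Fam$ is a valid even candidate. The odd candidates will be used to prove that the $\alpha_j$ are minimal.

\subsection{Nodes and Fresh Labels}

A \emph{node} is a finite binary string, and $\lambda$ is the empty string. We write $\sigma\subseteq\rho$ if $\rho$ extends $\sigma$, and $\sigma\subset\rho$ if the extension is proper. The outcome $0$ is to the left of $1$. A \emph{guard node} is a node $\eta$ ending in $0$. Its candidate is $\gamma_\eta=\gamma_{|\eta|-1}$.

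The numbers that we enumerate into sets are called \emph{labels}. We divide $\om$ effectively into an infinite set of \emph{keys} and, for each node $\xi$, an infinite set of \emph{$\xi$-tags}. A label is \emph{fresh} if it has not been issued before. For a guard node $\eta$, the \emph{visible} labels are the members of
\[
V_\eta=\{\text{keys}\}\cup\{\xi\text{-tags}:\xi\supseteq\eta\}.
\]

\section{Virtual Targets, Anchors and Blocks}\label{sec:targets}

For each computable numbering $\gamma_p$ of $\Fam$ we shall obtain a c.e.\ set $U_p$ with $\gamma_p(U_p)=\Fam$. The virtual target of $\gamma_p$ is $\gamma_p\circ\Lambda_p$, where $\Lambda_p$ enumerates $U_p$. If $\gamma_p$ is minimal, it reduces to this target, and so has a retraction to $U_p$. We now describe the objects used to attack such retractions.

\subsection{Sites and Objects}

Indices $x$ are allocated in increasing order. Each becomes either an \emph{anchor} or a \emph{fork}. An anchor names the same set in all $n$ numberings. A fork $x$ has $n$ \emph{pawns} $(x,1),\dots,(x,n)$, and the pawn $(x,j)$, of type $j$, determines $\alpha_j(x)$. A set of pawns is \emph{full} if it has exactly one pawn of each type. Pawns are grouped into \emph{blocks}, each of which is a singleton or is full. Anchors and blocks are called \emph{objects}.

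Every object lies at a \emph{site}. A site has an \emph{owner}, which is a node, and a \emph{core}, which is a finite set of labels. The last key issued for the site is its \emph{current key}, and it belongs to the core. A site holds finitely many anchors and at most one block. A site created with owner $\sigma$ is of one of three kinds.
\begin{itemize}
\item A \emph{source} has no anchors.
\item A \emph{station} has one anchor of \emph{pace} $\xi$ for each $\xi\subseteq\sigma$.
\item A \emph{trap of pace $\eta$}, where $\eta\subseteq\sigma$, has one anchor of pace $\xi$ for each $\xi$ with $\eta\subseteq\xi\subseteq\sigma$. Its block is called a \emph{bait} and has pace $\eta$.
\end{itemize}
The anchors of a new site are newly allocated indices. An object of pace $\xi$ has its own finite list of $\xi$-tags, which starts with one fresh tag. Blocks other than baits have no pace and no tags of their own.

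The \emph{value} of an object is the core of its site together with the object's own tags. At the end of each stage, we enumerate the value of each anchor $x$ into all of $\alpha_1(x),\dots,\alpha_n(x)$. For each pawn $(x,j)$, we enumerate the value of its block into $\alpha_j(x)$.

The \emph{territory} of a node is the union of the values of the objects at the sites it owns. We also say that the node owns these objects and their pawns.

\subsection{Operations}

Sites are changed only by the following operations.

\begin{description}[leftmargin=1.5em]
\item[Open] Allocate a fork $x$. Create a source whose block consists of the pawns of $x$ and whose core consists of a fresh key, called the \emph{key of $x$}.

\item[Split] Replace the source of $x$ by $n$ stations with the same owner. The $j$th has block $\{(x,j)\}$. Its core consists of the key of $x$ and a fresh key, called the \emph{key of $(x,j)$}.

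\item[Move] Take blocks $B_1,\dots,B_r$ whose union is full and which lie at stations or traps with a common owner. Create a station or trap with that owner. Its block is $B_1\cup\dots\cup B_r$, and its core consists of the labels in the values of the $B_i$ and a fresh key. Remove each $B_i$ from its old site, and issue a fresh key for that site. The new block counts as a new object, even if $r=1$.

\item[Advance] Given an object of pace $\xi$, put all of its tags except the newest into the core of its site. Then give the object a fresh $\xi$-tag.

\item[Transfer] Given $\sigma$, make $\sigma$ the owner of all sites owned by its proper extensions. Anchors and paces are unchanged.

\item[Collapse] Given a node with nonempty territory $D$, remove all of its sites. For every anchor or fork $x$ represented at these sites, put $\alpha_1(x)=\dots=\alpha_n(x)=D$ permanently. We call $D$ a \emph{collapsed set}, and say that these indices are \emph{collapsed}.
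\end{description}

No operation decreases the set assigned to an anchor or a pawn, so the enumerations above are consistent.

\begin{lemma}\label{lem:inv}
The following hold at all times.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The territories and the collapsed sets are pairwise disjoint, and they contain all issued labels. The pawns of a fork have a common owner. A label leaves the territory of $\rho$ only when that whole territory passes to a proper initial segment of $\rho$ or is collapsed.
\item After its creation, a site gains only labels issued for it or for its objects. Labels pass from one site to another only when the block of the first is split or moved.
\item The current key of a site occurs only in values of objects at that site. A tag of an object that is not in the core of its site occurs in the value of no other object. This applies in particular to its newest tag.
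\item If the value of a block contains the key of a fork $y$, then the block contains a pawn of $y$. If it contains the key of $(y,j)$, then the block contains $(y,j)$.
\item Suppose that the owner of a site $C$ extends $\eta$. Then every pace at $C$ is comparable with $\eta$. If $C$ is a station, or if some object at $C$ has pace $\xi\subseteq\eta$, then $C$ has an anchor of pace $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each operation preserves (a)--(d). For (a), a move combines labels from one territory only. For (c), a departing block carries only the core and its own tags, and the site it leaves is either removed or given a new current key. For (d), a key enters a new site only together with a block whose value contains it, and blocks are divided only at sources. For (e), every pace at $C$ is an initial segment of the first owner of $C$, and the first owner extends the present one. The last assertion now follows from the definitions of stations and traps.
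\end{proof}

\subsection{The Trap Mechanism}

Here is the idea in informal terms. A guard node puts into $U_p$ one $\gamma_p$-index for each source and for each anchor whose tags it can see. We call these indices guards. An anchor advances only after its guard has shown the newest tag, so this guard can never leave the anchor. Nevertheless, an anchor that advances infinitely often converges to the core of its site. The guard of a source can travel, but when the fork is split it can follow only one pawn.

If the travelling guards always follow pawns of type $j$, then $\alpha_j\le\gamma_p$. Otherwise we can collect a full block that no guard accompanies, and we make it a bait. Every $\alpha_j$ already has an index for the bait, whereas $\gamma_p$ must supply an index $z^*$ that is not a guard. We can afford to leave $z^*$ out of $U_p$, because the bait converges to the same set as an anchor of the trap. A retraction to $U_p$ must therefore send $z^*$ to the guard of an anchor of the trap. As soon as it does, we move the bait away, and the retraction is wrong.

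\section{The Priority Construction}\label{sec:construction}

We meet the following requirements, where $i$ and $j$ are types.

\begin{description}[leftmargin=1.5em]
\item[$\mathcal D_{i,j,k}$] If $i\ne j$, then $\varphi_k$ does not reduce $\alpha_i$ to $\alpha_j$.
\item[$\mathcal R_{p,k}$] If $\gamma_p$ is a numbering of $\Fam$ and $\varphi_k$ is a retraction of $\gamma_p$ to $U_p$, then $\alpha_j\le\gamma_p$ for some $j$.
\item[$\mathcal M_{j,e}$] If $\alpha_j(W_e)=\Fam$, then $\alpha_j$ has a retraction to $W_e$.
\end{description}

The requirements $\mathcal M_{j,e}$ need no modules. The requirements $\mathcal D_{i,j,k}$ with $i\neq j$ are assigned effectively to the even levels of the tree, one to each level. A node $\sigma$ of length $2\langle p,k\rangle+1$ with $\sigma(p)=0$ works for $\mathcal R_{p,k}$. We call it an \emph{$\mathcal R$-node}, and its guard node is
\[
\eta(\sigma)=\sigma\restriction(p+1).
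\]
The remaining nodes of odd length have a module that never acts.

\paragraph{\textbf{Conventions for the modules.}}
Every module starts in State~1. To \emph{reset} a node is to return its module to State~1 and discard the module's parameters. A \emph{run} lasts from the start of the construction, or from a reset, until the next reset. An $\mathcal R$-node is \emph{unsprung} while it is in State~1, 2 or~3.

Apart from running its module, a guard node $\eta$ \emph{appoints} $\gamma_\eta$-indices as \emph{$\eta$-guards} or as \emph{witnesses}. Appointments are never cancelled, even by a reset. A number may be appointed more than once.

An \emph{$\eta$-object} is an object whose owner extends $\eta$. Relative to $\eta$, a number $z$ \emph{matches} an object $P$ at stage $s$ if
\[
\gamma_\eta(z)[s]\cap V_\eta=(\text{the value of $P$ at the start of stage $s$})\cap V_\eta .
\]
A block is \emph{$\eta$-exposed} if no $\eta$-guard appointed so far matches it. The node $\eta$ is \emph{ready} at stage $s$ if both of the following hold.
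\begin{enumerate}[label=\textup{(R\arabic*)}]
\item If $z$ has been appointed by $\eta$, and $\gamma_\eta(z)[s]$ meets the territory of a node extending $\eta$, then $z$ matches some $\eta$-object.
\item Every $\eta$-object is matched by some $z\le s$.
\end{enumerate}

\paragraph{\textbf{Operational semantics of a stage.}}
Stage $s$ begins with a visit to $\lambda$. A visit to $\sigma$ proceeds as follows.
\begin{enumerate}
\item If $\sigma$ is a guard node, execute its guard routine. If the routine aborts a trap, stop visiting nodes.
\item Execute the current state of the module of $\sigma$. If the module \emph{acts}, that is, performs an operation, stop visiting nodes. Its new state is executed only at a later visit.
\item If $|\sigma|=s$, stop visiting nodes. Otherwise visit $\sigma^\frown0$ if it is ready, and $\sigma^\frown1$ if it is not.
\end{enumerate}
When the visits are over, advance once every existing object whose pace was visited at this stage, whoever owns it. Next reset all nodes to the right of the last visited node, and collapse each of their nonempty territories. Finally, update the sets $\alpha_j(x)$.

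A \emph{$\sigma$-stage} is a stage at which $\sigma$ is visited. Every test in a stage is made before any operation of that stage. Only finitely many sites and appointments exist at any time, so each stage is effective.

\subsection{The Guard Routine}

At a visit to a guard node $\eta$, do the following in order. In each appointment, choose the least number matching the object; one exists by (R2).

\begin{enumerate}[label=\textup{(G\arabic*)}]
\item Appoint an $\eta$-guard for each $\eta$-object that has none and is either the block of a source or an anchor of pace $\xi\supseteq\eta$.
\item Appoint a witness for each $\eta$-object that is a bait of pace $\eta$ and has no witness.
\item Consider in order of creation the $\eta$-objects $B$ that are baits of pace $\xi\supset\eta$. If $B$ is not $\eta$-exposed, pass to the next one. If it is, let $\rho$ be its owner.
\begin{itemize}
\item If there is an unsprung $\mathcal R$-node $\sigma\subseteq\rho$ with $\eta(\sigma)=\eta$, then \emph{abort} the trap: move $B$ to a new station and end the routine.
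\item Otherwise appoint an $\eta$-guard for $B$.
\end{itemize}
\end{enumerate}

\subsection{Module for \texorpdfstring{$\mathcal D_{i,j,k}$}{D}}

Let $\sigma$ work for $\mathcal D_{i,j,k}$.

\begin{description}[leftmargin=*,style=nextline]
\item[State 1 (start)] Open a fork $x$ with owner $\sigma$, and go to State~2.
\item[State 2 (diagonalization)] Wait until $\varphi_{k,s}(x){\downarrow}=x$. Then split $x$, and do nothing more in this run.
\end{description}

\subsection{Module for \texorpdfstring{$\mathcal R_{p,k}$}{R} (Dynamic Trap)}

Let $\sigma$ work for $\mathcal R_{p,k}$, and let $\eta=\eta(\sigma)$.

\begin{description}[leftmargin=*,style=nextline]
\item[State 1 (start)] Open a fork $x_\sigma$ with owner $\sigma$, and go to State~2.

\item[State 2 (make the candidate choose a type)] Split $x_\sigma$, and go to State~3.

\item[State 3 (collect a bait)] Wait until there are $\eta$-exposed blocks $B_1,\dots,B_r$ whose union is full and which lie at stations or traps owned by nodes extending $\sigma$ (including $\sigma$ itself). Then \emph{spring}, as follows. Transfer to $\sigma$ all sites of its proper extensions, and reset those nodes. Move the first such collection of blocks to a new trap $T$ of pace $\eta$. Go to State~4.

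\item[State 4 (trap evaluation)] Wait for a stage $s$ at which $T$ still holds its bait, the bait has a witness $z^*$, and $\varphi_{k,s}(z^*)$ converges to the $\eta$-guard of an anchor of $T$. Then \emph{release} the bait by moving it to a new station, and do nothing more in this run.
\end{description}

Note that whenever a node $\sigma$ is reset, all nodes extending $\sigma$ are reset and lose all their sites.

\section{Verification}\label{sec:verification}

We first identify the true path and the family $\Fam$. We then study guards and define the sets $U_p$. Finally we analyse the two outcomes of an $\mathcal R$-module.

A site or object is \emph{permanent} if it is never removed. The owner of a site changes only to shorter nodes, so a permanent site has a \emph{final owner}. The same holds for an index that is never collapsed. A \emph{permanent $\eta$-object} is a permanent object whose final owner extends $\eta$; it is an $\eta$-object from its creation on. Final values and final cores are the unions over all stages.

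\begin{lemma}\label{lem:path}
There is an infinite path $\pi$ such that the following hold for every $\sigma\subset\pi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Nodes to the left of $\sigma$ are visited at only finitely many stages, and $\sigma$ is reset and acts only finitely often.
\item At infinitely many stages a successor of $\sigma$ is visited.
\item All but finitely many permanent sites have a final owner extending $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define $\pi$ by induction, starting from $\lambda$. Suppose that $\sigma$ is visited infinitely often, that nodes to its left are visited at finitely many stages, and that its proper initial segments act finitely often. Then $\sigma$ is reset finitely often. A module acts at most four times in a run, so (a) holds.

Suppose that almost every visit to $\sigma$ ended with an abort by its guard routine. Then from some stage on no module at a node extending $\sigma$ would act, so these nodes would acquire no new baits. This is impossible, since each abort removes one of their baits. Hence (b) holds. Continue $\pi$ with the leftmost successor of $\sigma$ that is visited infinitely often.

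For (c), a node to the right of $\sigma$ loses its sites at every $\sigma$-stage, so it is not a final owner. The proper initial segments of $\sigma$ and the nodes to its left act finitely often in total. They obtain finitely many sites through these actions, and at most one more for each of their finitely many baits through aborts.
\end{proof}

We shall use the following observation repeatedly:
\begin{equation}\label{eq:core}
\parbox{0.85\textwidth}{if a permanent object has no pace, or has its pace on $\pi$, then its final value is the final core of its site.}
\end{equation}
In the second case the object advances infinitely often, so each of its tags enters the core.

\begin{lemma}\label{lem:family}
The family $\Fam$ consists of the collapsed sets and the final values of permanent objects. Each $\alpha_j$ is a computable numbering of $\Fam$, and $\alpha_i\not\le\alpha_j$ for $i\ne j$.
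\end{lemma}

\begin{proof}
Infinitely many forks are opened along $\pi$, so every index is allocated. A pawn has finitely many successive owners. While it belongs to one owner, that owner is not reset and so springs at most once. Every move other than a springing takes a block from a trap to a station. Hence each pawn is moved finitely often. It follows that each $\alpha_j(x)$ is a collapsed set or the final value of a permanent object.

Conversely, collapsed sets, permanent anchors and permanent full blocks have indices in every $\alpha_j$. A permanent singleton block lies at a station. By \eqref{eq:core}, it has the same final value as the anchor of pace $\lambda$ there. So all the $\alpha_j$ have the stated range. They are computable because the construction is effective.

Let $\sigma\subset\pi$ work for $\mathcal D_{i,j,k}$, and let $x$ be the fork of its final run. The pawns of $x$ are never transferred, moved or collapsed. If $\varphi_k(x)=x$, then $x$ is split, and the key of $(x,i)$ lies in $\alpha_i(x)\setminus\alpha_j(x)$. If $\varphi_k(x)=y\ne x$, then the source of $x$ is permanent, and the key of $x$ lies in $\alpha_i(x)\setminus\alpha_j(y)$. Thus $\varphi_k$ does not reduce $\alpha_i$ to $\alpha_j$.
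\end{proof}

\begin{lemma}\label{lem:valid}
If $\gamma_p$ is valid, then $\pi(p)=0$.
\end{lemma}

\begin{proof}
Let $\eta=(\pi\restriction p)^\frown0$, and suppose that there are only finitely many $\eta$-stages. After them, no module at a node extending $\eta$ acts. New $\eta$-objects can then arise only from aborting one of finitely many existing traps. So from some stage $s_0$ on, the $\eta$-objects form a fixed finite set $\mathcal P$ of permanent objects. We may also assume that after $s_0$ no key is issued for their sites and no object of pace extending $\eta$ advances. The visible parts of their values are therefore constant and finite.

The final value of each $P\in\mathcal P$ is in $\Fam$, so it equals $\gamma_p(z)$ for some $z$. This $z$ matches $P$ at all large stages. Hence (R2) holds at all large stages.

Let $z$ be one of the finitely many numbers appointed by $\eta$. Suppose that at some stage $s\ge s_0$ the set $\gamma_p(z)[s]$ meets the territory of a node extending $\eta$. Then $\gamma_p(z)\in\Fam$ by validity. By Lemmas \ref{lem:inv}(a) and~\ref{lem:family}, it is the final value of some $P\in\mathcal P$. So $z$ matches $P$ at all large stages, and (R1) also holds at all large stages.

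Thus $\eta$ is ready at almost every stage. By Lemma~\ref{lem:path}(b) it is visited infinitely often, a contradiction.
\end{proof}

\begin{lemma}\label{lem:confine}
Let $\eta$ be a guard node.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $P$ be an $\eta$-object that is the block of a source or has pace extending $\eta$. Suppose that $z$ matches $P$ at an $\eta$-stage $s$ and is appointed by $\eta$ at or before stage $s$. Then at every $\eta$-stage $t\ge s$ at which $P$ is still an $\eta$-object, $z$ matches $P$ and no other object.
\item Suppose that $\eta\subset\pi$ and $\gamma_\eta$ is valid. If $z$ matches a permanent $\eta$-object $P$ at infinitely many stages, then $\gamma_\eta(z)$ is the final value of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $c$ be the key of the source in the first case, and the newest tag of $P$ at the start of stage $s$ in the second. Then $c$ is visible, lies in $\gamma_\eta(z)[s]$, and occurs in the value of no other object. So $z$ matches only $P$ at stage $s$.

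Let $s'$ be the next $\eta$-stage, and suppose that $P$ is then still an $\eta$-object. If $P$ has a pace, it advances only at $\eta$-stages. So it has advanced at most once since the start of stage $s$, and $c$ is not yet in the core. In both cases, Lemma~\ref{lem:inv}(c) shows that at the start of stage $s'$ the label $c$ still occurs only in the value of $P$. By (R1), $z$ matches some object at stage $s'$, and this object must be $P$. The claim follows by induction.

(b) The set $\gamma_\eta(z)$ and the final value of $P$ have the same visible part. At most two keys are ever issued for the site $C$ of $P$, and $\gamma_\eta(z)$ contains the last one. By validity and Lemma~\ref{lem:inv}(a),(c), the set $\gamma_\eta(z)$ is the final value of an object $Q$ at $C$. By Lemma~\ref{lem:inv}(e), an object at $C$ whose own tags are not visible has pace $\xi\subset\eta$, and so falls under \eqref{eq:core}. Hence, outside $V_\eta$, the final values of $P$ and $Q$ both agree with the final core of $C$. They are therefore equal.
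\end{proof}

Suppose that $\gamma_p$ is valid, and let $\eta=\pi\restriction(p+1)$. Let $x$ be a fork that is never collapsed and whose final owner extends $\eta$. Its source receives an $\eta$-guard at the first $\eta$-stage after $x$ is opened, before $x$ can be split. Whenever the source of a fork $x$ receives an $\eta$-guard, we denote that guard by $z_x$.

If $\gamma_p$ is a numbering of $\Fam$, we define
\[
U_p=\{z:z\text{ is ever an $\eta$-guard}\}\ \cup\ \{z:\gamma_p(z)\text{ meets a collapsed set}\}\ \cup\ F_p .
\]
Here $F_p$ consists of one $\gamma_p$-index for the final value of each permanent object whose final owner does not extend $\eta$. The set $F_p$ is finite by Lemma~\ref{lem:path}(c), so $U_p$ is c.e. The construction never refers to $F_p$.

\begin{lemma}\label{lem:cover}
If $\gamma_p$ is a numbering of $\Fam$, then $\gamma_p(U_p)=\Fam$.
\end{lemma}

\begin{proof}
Let $\eta=\pi\restriction(p+1)$. It suffices to find an $\eta$-guard naming the final value of each permanent $\eta$-object $P$.

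If $P$ is the block of a source or an anchor of pace extending $\eta$, then (G1) gives it a guard. If $P$ is a bait of pace properly extending $\eta$, take an $\eta$-stage after its creation at which the guard routine of $\eta$ makes no abort. At the end of (G3), some guard matches $P$. In these cases Lemma~\ref{lem:confine} shows that the guard names the final value of $P$.

In the remaining cases, $P$ is the block of a station or has pace $\xi\subseteq\eta$. By Lemma~\ref{lem:inv}(e), its site has an anchor of pace $\eta$. By \eqref{eq:core}, that anchor has the same final value as $P$, and it has already been dealt with.
\end{proof}

The next lemma shows that when exposed blocks are moved, no guard can follow them.

\begin{lemma}\label{lem:exposed}
Suppose that at an $\eta$-stage $s$ some $\eta$-exposed $\eta$-objects $B_1,\dots,B_r$ are moved to a permanent site $C$, which is a station or a trap of pace $\eta$. Let $L$ be the set of labels that ever occur in values of objects at $C$. Let $z$ be an $\eta$-guard appointed at or before a stage $t\ge s$. Then either $z$ has by then been appointed for an anchor of $C$, or
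\[
\gamma_\eta(z)[t]\cap V_\eta\not\subseteq L .
\]
\end{lemma}

\begin{proof}
Let $K$ be the union of the values of the $B_i$ at the start of stage $s$. By Lemma~\ref{lem:inv}(b), the set $L$ consists of $K$ and the labels issued for $C$ and its objects.

Suppose first that $z$ was appointed as a guard before the move. It suffices to find in $\gamma_\eta(z)[s]\setminus K$ a visible label issued before the move. If $\gamma_\eta(z)[s]$ meets no territory of a node extending $\eta$, take a key that it contained when $z$ was appointed. Otherwise $z$ matches an $\eta$-object $P$ at stage $s$, either by (R1) or because it has just been appointed. There are three cases.
\begin{enumerate}
\item The site of $P$ holds none of the $B_i$. Take its current key.
\item The site of $P$ holds some $B_i$, and $P$ is an anchor of pace extending $\eta$. Take the newest tag of $P$.
\item The site of $P$ holds some $B_i$, and $P$ is either $B_i$ or an anchor of pace $\xi\subset\eta$. In the latter case $B_i$ has no pace or has pace contained in $\xi$, so neither $P$ nor $B_i$ has visible tags of its own. Either way $z$ matches $B_i$. This is impossible, since $B_i$ is exposed.
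\end{enumerate}
In the first two cases, the chosen label is outside $K$ by Lemma~\ref{lem:inv}(c).

Now suppose that $z$ is appointed after the move, for an object that is not an anchor of $C$. The block of $C$ never receives an $\eta$-guard, so this object lies at a site $C'\ne C$. The key of $C'$ that is current at the appointment lies in $\gamma_\eta(z)[t]$. It was not issued for $C$, and it is not in $K$ by Lemma~\ref{lem:inv}(c). So it is not in $L$.
\end{proof}

\begin{lemma}\label{lem:sprung}
Let $\gamma_p$ be a numbering of $\Fam$, and let $\sigma\subset\pi$ work for $\mathcal R_{p,k}$. If $\sigma$ springs in its final run, then $\varphi_k$ is not a retraction of $\gamma_p$ to $U_p$.
\end{lemma}

\begin{proof}
Let $\eta=\eta(\sigma)$, and let $T$ be the trap created in the final run. The sites that $\sigma$ owns from then on are never transferred or collapsed. In particular, $T$ is permanent.

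\smallskip
\noindent\emph{Step 1: $T$ is never aborted.}

Suppose that a guard node $\eta'$ aborts $T$, moving the bait to a station $C$. At that moment there is an unsprung $\mathcal R$-node $\sigma'\subseteq\sigma$ with $\eta(\sigma')=\eta'$. Since $\sigma$ has sprung, $\sigma'\subset\sigma$. When $\sigma$ sprang, $\sigma'$ was visited and did not act, so it had already left States 1 and~2. After that stage $\sigma'$ neither springs nor is reset, since either event would reset $\sigma$. Thus $\sigma'$ stays in State~3 forever.

The block of $C$ is full and is never moved. Consider a later stage at which the module of $\sigma'$ is executed. By Lemma~\ref{lem:exposed}, applied to $\eta'$, an $\eta'$-guard matching this block must be the guard of an anchor of $C$. By Lemma~\ref{lem:confine}(a), such a guard matches only its anchor. So the block is $\eta'$-exposed and $\sigma'$ springs, a contradiction.

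\smallskip
By Step~1, the bait receives a witness $z^*$ at the first $\eta$-stage after its creation. Assume for a contradiction that $\varphi_k$ is a retraction to $U_p$, and put $w=\varphi_k(z^*)$. Then
\[
w\in U_p\qquad\text{and}\qquad\gamma_p(w)=\gamma_p(z^*).
\]

\smallskip
\noindent\emph{Step 2: the bait is released.}

Otherwise the bait is permanent, and by Lemma~\ref{lem:confine} its final value is $\gamma_p(z^*)=\gamma_p(w)$. By Lemma~\ref{lem:inv}(a), this set meets no collapsed set, and $w\notin F_p$. So $w$ is an $\eta$-guard. By Lemma~\ref{lem:exposed}, it is the guard of an anchor of $T$. Then the wait in State~4 ends and the bait is released after all.

\smallskip
\noindent\emph{Step 3: the release separates $w$ from $z^*$.}

At the stage of the release, $w$ is the $\eta$-guard of an anchor of $T$. By Lemma~\ref{lem:confine}(a), $w$ matches this anchor and $z^*$ matches the bait. Let $a$ and $b$ be the newest tags of the anchor and of the bait at the start of this stage. Then $a\in\gamma_p(w)$ and $b\in\gamma_p(z^*)$.

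Neither tag is in the core of $T$ when the bait leaves. The bait does not carry $a$, and $T$ never holds another block, so $a$ only ever occurs at $T$. The bait is removed before it can advance again, so $b$ never occurs in the value of an anchor of $T$. Hence no member of $\Fam$ contains both $a$ and $b$. This contradicts $\gamma_p(w)=\gamma_p(z^*)$.
\end{proof}

\begin{lemma}\label{lem:unsprung}
Let $\gamma_p$ be valid, and let $\sigma\subset\pi$ work for $\mathcal R_{p,k}$. If $\sigma$ does not spring in its final run, then there is a type $j$ such that
\begin{equation}\label{eq:follow}
\parbox{0.85\textwidth}{$\gamma_p(z_x)=\alpha_j(x)$ for every fork $x$ that is never collapsed and whose final owner extends $\sigma$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta=\eta(\sigma)$. A \emph{checking stage} is a stage of the final run of $\sigma$ at which its module is executed in State~3. There are infinitely many checking stages. During the final run, proper extensions of $\sigma$ are visited only at checking stages, and no node $\tau\subseteq\sigma$ springs. Call an object \emph{local} if its owner extends $\sigma$.

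\smallskip
\noindent\emph{Step 1: if an $\eta$-guard $z$ matches a local block $B$ at a checking stage, then $z=z_y$ for a fork $y$ with a pawn in $B$.}

Let $P$ be an object for which $z$ has been appointed as a guard, and let $c$ be the current key of its site at the appointment. Since $z$ matches $B$, the key $c$ lies in the value of $B$. By Lemma~\ref{lem:inv}(a), $c$ has been in territories of nodes extending $\sigma$ ever since it was issued. So it was issued during the final run of $\sigma$, and $P$ was local at the appointment.

The node $\sigma$ is unsprung throughout that run, so (G3) appoints no $\eta$-guard for a local bait. Hence $P$ is not a bait. If $P$ were an anchor, it would still exist and be local, and by Lemma~\ref{lem:confine}(a) $z$ would not match $B$. So $P$ was the block of the source of a fork $y$, and $c$ is the key of $y$. By Lemma~\ref{lem:inv}(d), $B$ contains a pawn of $y$.

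\smallskip
\noindent\emph{Step 2: choice of $j$.}

Let $x_\sigma$ be the fork opened by $\sigma$ in its final run. After the split, its pawns stay at their $n$ stations forever. At the first checking stage, (R1) shows that $z_{x_\sigma}$ matches an object whose value contains the key of $x_\sigma$. This object lies at one of these stations, say the $j$th. From then on, the approximation to $\gamma_p(z_{x_\sigma})$ contains the key of $(x_\sigma,j)$, so $z_{x_\sigma}$ does not match $\{(x_\sigma,i)\}$ for any $i\ne j$. By Step~1, these $n-1$ singletons are $\eta$-exposed at every checking stage.

It follows that, at every checking stage, every local block $B$ with a pawn of type $j$ is matched by an $\eta$-guard. If $B$ lies at a source, this holds by (G1) and Lemma~\ref{lem:confine}(a). If $B$ lies elsewhere and were exposed, then $\sigma$ would spring: it could use $B$ alone if $B$ is full, and $B$ with the $n-1$ singletons otherwise.

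\smallskip
\noindent\emph{Step 3: at a checking stage, a local block $B$ containing $(x,j)$ is matched by $z_x$.}

By Steps 1 and~2, $B$ is matched by $z_y$ for a fork $y$ with a pawn in $B$. If $B$ is a singleton or lies at a source, then $y=x$.

Otherwise $y$ was split during the final run of $\sigma$, by a node extending $\sigma$. Singleton blocks are moved only when a node springs. So at the start of the first checking stage after that split, $\{(y,j)\}$ was still a local block at its first station. By the singleton case, $z_y$ matched it, and so had acquired the key of $(y,j)$. Since $z_y$ now matches $B$, this key lies in the value of $B$. By Lemma~\ref{lem:inv}(d), $(y,j)\in B$. A block has at most one pawn of type $j$, so $y=x$.

\smallskip
Now let $x$ be as in \eqref{eq:follow}. The pawn $(x,j)$ ends in a permanent local block, whose final value is $\alpha_j(x)$. By Step~3, $z_x$ matches this block at all large checking stages. Lemma~\ref{lem:confine}(b) gives $\gamma_p(z_x)=\alpha_j(x)$.
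\end{proof}

\begin{lemma}\label{lem:reduction}
Let $\gamma_p$ be valid, let $\eta=\pi\restriction(p+1)$, and let $\sigma$ be any node with $\eta\subseteq\sigma\subset\pi$. If \eqref{eq:follow} holds for $\sigma$ and $j$, then $\alpha_j=\gamma_p\circ h$ for some total computable $h$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:path}(c), only finitely many indices are never collapsed and have a final owner that does not extend $\sigma$. Define $h$ on these by a finite table, using validity. For any other $x$, run the construction until a number $z$ with one of the following properties is found, and put $h(x)=z$.
\begin{enumerate}
\item The index $x$ has been collapsed to a set $D$, and $\gamma_p(z)$ meets $D$.
\item The index $x$ is a fork, and $z=z_x$.
\item The index $x$ is an anchor of pace extending $\eta$, and $z$ is its $\eta$-guard.
\item The index $x$ is an anchor of pace $\xi\subset\eta$, and $z$ is the $\eta$-guard of the anchor of pace $\eta$ at the same site.
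\end{enumerate}

Suppose that $x$ is eventually collapsed to $D$. The search halts, because $D$ has a $\gamma_p$-index. In cases (2)--(4), the set $\gamma_p(z)$ contains a key that belongs to $\alpha_j(x)=D$. So in every case $\gamma_p(z)$ meets $D$. No other member of $\Fam$ meets $D$, and hence $\gamma_p(z)=D=\alpha_j(x)$.

Suppose that $x$ is never collapsed. Then its final owner extends $\sigma$. If $x$ is a fork, the search halts in case (2), and the answer is correct by \eqref{eq:follow}. If $x$ is an anchor, the search halts in case (3) or (4), by Lemma~\ref{lem:inv}(e) and (G1). The answer is correct by Lemma~\ref{lem:confine}, together with \eqref{eq:core} in case~(4).
\end{proof}

\begin{lemma}\label{lem:minimal}
Each $\alpha_j$ is minimal.
\end{lemma}

\begin{proof}
Suppose that $\alpha_j(W_e)=\Fam$, and let $\gamma_p$ be the odd candidate for $(j,e)$. It is valid, so $\eta=\pi\restriction(p+1)$ is a guard node.

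Let $x$ be a fork whose source receives an $\eta$-guard $z_x$ at stage $s$. Then $\gamma_p(z_x)[s]$ contains the key of $x$. So $z_x\in W_e$, and $\alpha_j(z_x)[s]$ contains that key. As the source has not yet been split, $x$ is the only index with this property. Hence $z_x=x$ and $\gamma_p(z_x)=\alpha_j(x)$.

Thus \eqref{eq:follow} holds with $\sigma=\eta$. Lemma~\ref{lem:reduction} gives a total computable $h$ with $\alpha_j=\gamma_p\circ h$. Every $\alpha_j(x)$ is nonempty, so $h(x)\in W_e$ and $\alpha_j(h(x))=\alpha_j(x)$. Therefore $h$ is a retraction of $\alpha_j$ to $W_e$, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas \ref{lem:family} and~\ref{lem:minimal}, the maps $\alpha_1,\dots,\alpha_n$ are pairwise inequivalent minimal computable numberings of $\Fam$.

Let $\gamma$ be any minimal computable numbering of $\Fam$, and choose $p$ with $\gamma=\gamma_p$. By Lemmas \ref{lem:cover} and~\ref{lem:criterion}, some $\varphi_k$ is a retraction of $\gamma$ to $U_p$. By Lemma~\ref{lem:valid}, the node $\sigma=\pi\restriction(2\langle p,k\rangle+1)$ works for $\mathcal R_{p,k}$. By Lemma~\ref{lem:sprung}, it does not spring in its final run. Lemmas \ref{lem:unsprung} and~\ref{lem:reduction} then give $\alpha_j\le\gamma$ for some $j$. Since $\gamma$ is minimal, $\gamma\equiv\alpha_j$.
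\end{proof}

\section{Conclusion}

For each finite $n\ge2$ we have constructed a family of c.e.\ sets whose Rogers semilattice has exactly $n$ minimal elements. Countability is therefore the only restriction on the number of minimal computable numberings of a family. The same holds for families of partial computable functions, as one sees by replacing each set with the function that is $0$ on that set and undefined elsewhere.

Repetitions are essential to the construction: several anchors at a site may name the same set, and whether they do depends on the true path. By Goncharov's theorem \cite{Goncharov1983}, no family as in Theorem~\ref{thm:main} has a Friedberg numbering. We do not know whether such a family can have two inequivalent positive numberings.

\begin{thebibliography}{99}

\bibitem{Badaev1992}
S.~A.~Badaev,
\emph{On minimal enumerations},
Siberian Adv.\ Math.\ \textbf{2} (1992), no.~1, 1--30.

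\bibitem{BG2000}
S.~A.~Badaev and S.~S.~Goncharov,
\emph{The theory of numberings: open problems},
in \emph{Computability Theory and Its Applications},
Contemp.\ Math., vol.~257, Amer.\ Math.\ Soc., Providence, RI, 2000, pp.~23--38.

\bibitem{Cintioli2026}
P.~Cintioli,
\emph{A computably enumerable many-one degree with no least finite-one degree},
arXiv:2604.10879, 2026.

\bibitem{Ershov1977}
Yu.~L.~Ershov,
\emph{Theory of Numberings} (in Russian),
Nauka, Moscow, 1977.

\bibitem{Ershov1999}
Yu.~L.~Ershov,
\emph{Theory of numberings},
in \emph{Handbook of Computability Theory}, E.~R.~Griffor (ed.),
Stud.\ Logic Found.\ Math., vol.~140, North-Holland, Amsterdam, 1999, pp.~473--503.

\bibitem{Faiz2023}
M.~Kh.~Faizrahmanov,
\emph{Two theorems on minimal generally-computable numberings},
Moscow Univ.\ Math.\ Bull.\ \textbf{78} (2023), no.~3, 136--143.

\bibitem{Faiz2024}
M.~Kh.~Faizrahmanov,
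\emph{A family with a single minimal but not least numbering} (in Russian),
Sibirsk.\ Mat.\ Zh.\ \textbf{65} (2024), no.~2, 395--407.

\bibitem{Goncharov1980}
S.~S.~Goncharov,
\emph{Computable single-valued numerations},
Algebra and Logic \textbf{19} (1980), 325--356.

\bibitem{Goncharov1983}
S.~S.~Goncharov,
\emph{Positive numerations of families with one-valued numerations},
Algebra and Logic \textbf{22} (1983), 345--350.

\bibitem{Soare1987}
R.~I.~Soare,
\emph{Recursively Enumerable Sets and Degrees},
Springer-Verlag, Berlin, 1987.

\bibitem{Vyugin1973}
V.~V.~V'yugin,
\emph{On some examples of upper semilattices of computable enumerations},
Algebra and Logic \textbf{12} (1973), no.~5.

\end{thebibliography}
\end{document}
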